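# Gamma conjecture I for complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galkin and Iritani showed that Gamma conjecture I passes from a Fano manifold to a hypersurface whose class is proportional to $c_1$, assuming that the hypersurface satisfies Property $\mathcal O$. We prove a Lefschetz theorem for arbitrary nef line bundles, with no assumption on the spectrum of the subvariety. It gives Gamma conjecture I for Fano complete intersections in flag varieties of every type. We also settle Galkin and Iritani's problem on Property $\mathcal O$ for hypersurfaces, prove the modified Gamma conjecture I for toric complete intersections, and show that Property $\mathcal O$ and Gamma conjecture I always imply Gamma conjecture I′.

## 1. Introduction

### 1.1. The conjectures

Let $X$ be a Fano manifold of dimension $n\ge1$, with even cohomology $H(X)$ and Gamma class $\widehat\Gamma_X$. For $\tau\in H^2(X,\mathbb C)$ put $K_X(\tau)=c_1(X)\star_\tau$, and let $T_X(\tau)$ be the largest real part of an eigenvalue of $K_X(\tau)$. Let $s_X(\tau;t)$ be the flat section of the quantum connection attached to $\widehat\Gamma_X$. At $\tau=0$ it is $S(z)z^{-\mu}z^{c_1}\widehat\Gamma_X$ with $z=1/t$; see §2.

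Following [GHIKLS, HKLSu], we say that $X$ **satisfies Gamma I at** a real class $\tau$ if:

* $T_X(\tau)$ is a *simple rightmost* eigenvalue of $K_X(\tau)$, that is, it has algebraic multiplicity one and all other eigenvalues have smaller real part;
* $e^{T_X(\tau)t}s_X(\tau;t)$ grows at most polynomially as $t\to+\infty$.

Write the $J$-function as $J_X(t)=t^{c_1}\sum_k J_kt^k$. Gamma I at $0$ implies $J_X(t)/\langle \mathrm{pt},J_X(t)\rangle\to\widehat\Gamma_X$.

Let $r$ be the Fano index. **Property $\mathcal O$** says that the spectral radius $\rho$ of $K_X(0)$ is a simple eigenvalue, and that every eigenvalue of modulus $\rho$ is $\zeta\rho$ with $\zeta^r=1$. Under Property $\mathcal O$, Gamma I at $0$ is the original Gamma conjecture I of [GGI]. **Gamma conjecture I′** [GI] says that
$$\lim_{k\to\infty}\frac{\langle\alpha,J_{rk}\rangle}{\langle \mathrm{pt},J_{rk}\rangle}=\langle\alpha,\widehat\Gamma_X\rangle\qquad\text{for all }\alpha\in H_{\rm ev}(X)\text{ with }c_1\cap\alpha=0 .$$
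The *A-model conifold value* [GHIKLS] is $T_{\rm con}(X)=\limsup_k|k!\langle \mathrm{pt},J_k\rangle|^{1/k}$.

### 1.2. Previous results

Galkin and Iritani [GI] proved the following.

* Gamma conjecture I passes to a Fano hypersurface $Y$ of class proportional to $c_1(X)$, if $Y$ has Property $\mathcal O$ (Theorem 8.3). Their Problem 8.4 asks for the spectral radius for $Y$, and for a proof that $Y$ inherits Property $\mathcal O$.
* Gamma conjecture I holds for a toric complete intersection given by a nef partition, under five conditions on the mirror and the spectrum (Theorem 7.5).
* Gamma conjecture I′ holds for Grassmannians (§9). In general they derive it from Gamma conjecture I under an extra hypothesis on the quantum period. See [Hug, Hau] for related work.

Gamma conjecture I is also known for Grassmannians [GGI], Fano threefolds of Picard rank one [GZ], complete intersections in projective space [GI, SS, Ke], del Pezzo surfaces [HKLY], and all flag varieties [CL, Ch]. It was recently proved for hypersurfaces of bidegree $(1,1)$ in $\mathbb P^m\times\mathbb P^n$ [HKLSo].

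It fails for some toric manifolds [GHIKLS]. That paper conjectures that $T_{\rm con}(X)$ is always an eigenvalue of $K_X(0)$ (Conjecture 1.4), and that Gamma I holds at $0$ whenever $T_{\rm con}(X)$ is a simple rightmost eigenvalue (Conjecture 1.5). It proves the first when $X$ has a convenient Laurent polynomial mirror with nonnegative coefficients, and the second for toric manifolds.

### 1.3. New results

**Setting.** Let $L_1,\dots,L_l$ be nonzero nef line bundles on $X$ such that $A=c_1(X)-\sum_jL_j$ is ample. Let $\iota\colon Y\hookrightarrow X$ be the zero locus of a transverse section of $\bigoplus L_j$, nonempty and of positive dimension. If $l\ge2$, assume that the $L_j$ are globally generated; this is automatic on flag varieties and toric manifolds. We often omit $\iota^*$.

For a nonzero effective class $d$ put $G_d=\langle \mathrm{pt}\,\psi^{c_1\cdot d-2}\rangle_{0,1,d}$, which is $0$ if $c_1\cdot d=1$. Put $G_0=1$. Define
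$$c(\tau)=\sum_{A\cdot d=1}G_d\,e^{\tau\cdot d}\prod_j(L_j\cdot d)!,\qquad c_0=c(0),$$
$$\tau_u=\tau+\sum_jL_j\log u_j,\qquad \Phi_\tau(u)=T_X(\tau_u)-\sum_ju_j .$$
Since $K_X(\tau_u)$ is polynomial in $u$, the function $\Phi_\tau$ is continuous on $[0,\infty)^l$. It attains its maximum there (§2).

**Theorem A (Lefschetz theorem).**

1. For every complex $\tau$, we have $T_Y(\tau)+\operatorname{Re}c(\tau)\le\max\Phi_\tau$.
2. Let $\tau$ be real. Suppose that every maximum point $u$ of $\Phi_\tau$ lies in $(0,\infty)^l$, and that $X$ satisfies Gamma I at the corresponding $\tau_u$. Then $Y$ satisfies Gamma I at $\tau$, and $T_Y(\tau)=\max\Phi_\tau-c(\tau)$.
3. The hypothesis of (2) holds if the $L_j$ are ample and $X$ satisfies Gamma I at $\tau_u$ for all $u\in(0,\infty)^l$.

The conclusion of (2) concerns all of $H(Y)$, including classes that do not come from $X$.

The next theorem answers Problem 8.4 of [GI].

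**Theorem B.** Let $c_1(X)=rh$ with $h$ integral, and let $Y\in|ah|$ with $0<a<r$.

1. Write $\det(x-h\star_0\mid H(X))=x^m\prod_k(x^r-\nu_k)$ with all $\nu_k\neq0$. Then, for some $m'$,
$$\det(x-c_0-h\star_0\mid H(Y))=x^{m'}\prod_k(x^{r-a}-a^a\nu_k).$$
2. If $X$ satisfies Gamma I at $0$, so does $Y$, and
$$T_Y(0)=(r-a)\big(a^a(T_X(0)/r)^r\big)^{1/(r-a)}-c_0 .$$
3. Let $r$ be the index of $X$. If $X$ has Property $\mathcal O$ and $c_0=0$, then $Y$ has Property $\mathcal O$. The condition $c_0=0$ is automatic when $r-a\ge2$.
4. For $r-a=1$, Property $\mathcal O$ need not be inherited. The manifold $X=\mathbb P_{\mathbb P^4}(\mathcal O\oplus\mathcal O(3))\times(\mathbb P^1)^4$ satisfies Property $\mathcal O$ and Gamma conjecture I, but a smooth $Y$ of class $c_1(X)/2$ fails Property $\mathcal O$.

**Theorem C (flag varieties).** Let $X$ be a flag variety of any semisimple group. Then $Y$ satisfies Gamma I at every $\tau\in H^2(X,\mathbb R)$. If $X$ has Picard rank one, or if $c_0=0$, then $Y$ also satisfies Property $\mathcal O$ and Gamma conjecture I′.

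In particular, Property $\mathcal O$ and Gamma conjectures I and I′ hold for every smooth Fano complete intersection in a Grassmannian of any Lie type. Taking $l=0$, Gamma conjecture I′ holds for every flag variety. We do not decide Property $\mathcal O$ in higher Picard rank when $c_0\ne0$.

**Theorem D (toric complete intersections).** Let $X$ be toric. Then $e^{T_{\rm con}(Y)t}s_Y(0;t)$ grows at most polynomially as $t\to\infty$ in every sector $|\arg t|\le\pi/2-\epsilon$. Moreover, $Y$ satisfies Gamma I at $0$ if and only if $T_{\rm con}(Y)$ is a simple rightmost eigenvalue.

This proves Conjecture 1.5 of [GHIKLS] for $Y$. It requires neither a nef partition nor any condition on a mirror.

The proofs use two new facts about arbitrary Fano manifolds. The first proves Conjecture 1.4 of [GHIKLS].

**Theorem E.** Let $X$ be any Fano manifold.

1. All $G_d$ are nonnegative, and $T_{\rm con}(X)$ is an eigenvalue of $K_X(0)$.
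2. Property $\mathcal O$ and Gamma conjecture I imply Gamma conjecture I′, with exponentially fast convergence.

The use of a Laplace transform comes from [GI]. Lemma 2 below adapts the idea of counting sections of a fibration over $\mathbb P^1$, due to Seidel [Se]. The use of Perron–Frobenius theory follows [CL] and a remark of Ono. Related enumerative interpretations of $G_d$ appear in [To, Ma].

## 2. The quantum differential equation

Curve classes are taken modulo torsion, and degrees are complex degrees. Let $\mu=\deg-n/2$. Givental's operator is
$$M_X(\tau,z)=e^{\tau/z}\sum_de^{\tau\cdot d}M_d(z),\qquad M_0=\mathrm{id},\qquad M_d(z)\alpha=\mathrm{ev}_{2*}\Big(\frac{\mathrm{ev}_1^*\alpha}{z-\psi_2}\cap[\overline M_{0,2}(X,d)]^{\rm vir}\Big).$$
We use its standard properties [Gi1, Ir1]. It converges for $z\neq0$ and satisfies $z\partial_DM_X=M_X\circ(D\star_\tau)$ for $D\in H^2(X)$. Its inverse is the Poincaré adjoint of $M_X(\tau,-z)$. The term $M_d$ is homogeneous of degree $-c_1\cdot d$, where $\deg z=1$. The $H^0$-component of $M_d(1)1$ is $G_d$.

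Put
$$P_X(\tau;t)=M_X(\tau+c_1\log t,1)\,t^{-\mu},\qquad G_X(\tau;t)=\sum_dG_de^{\tau\cdot d}t^{c_1\cdot d}.$$
Then $s_X=P_X^{-1}\widehat\Gamma_X$ and $J_X(t)=t^{-n/2}P_X(0;t)1$. The quantum period $G_X$ is the $H^0$-component of $t^{-n/2}P_X1$. Homogeneity gives
$$D\star_{\tau+c_1\log t}=t\cdot t^{-\mu}(D\star_\tau)t^{\mu}.\tag{2.1}$$
Dropping the subscript $X$, we obtain
$$\partial_tP=P\,(K-\mu/t),\qquad\partial_DP=tP\,(D\star_\tau).\tag{2.2}$$
By Gronwall's inequality, for any covector $\xi$, for $t\geq1$, and for $\tau,\tau'$ in a bounded set,
$$\|\xi P(\tau;t)\|\le e^{Ct|\tau-\tau'|}\,\|\xi P(\tau';t)\|.\tag{2.3}$$

Gronwall's inequality also gives $\|P(\tau;t)\|\le Ce^{Ct}$ for bounded $\tau$ and $t\ge1$. Apply Cauchy's inequalities to $\sum_d e^{\tau\cdot d}t^{c_1\cdot d}M_d(1)$ and take $t=c_1\cdot d$. This gives $\|M_d(\pm1)\|\le C^{1+c_1\cdot d}/(c_1\cdot d)!$.

Fix $\theta\in(0,1)$ such that $\theta c_1-\sum L_j$ is nef. The number of effective classes of anticanonical degree $k$ grows polynomially in $k$. Hence, for $t\ge1$ and $\sigma=\max(1,|u_1|,\dots,|u_l|)$,
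$$\sum_d\|M_d(\pm1)\|\,|e^{\tau_u\cdot d}|\,t^{c_1\cdot d}\le C\exp(Ct\sigma^\theta).\tag{2.4}$$
This bound justifies the termwise integrations below. Similarly, (2.1) gives $T_X(\tau_u)=O(\sigma^\theta)$, so $\Phi_\tau(u)\to-\infty$ as $u\to\infty$.

For a function $F$, put $\operatorname{rate}(F)=\limsup_{t\to+\infty}t^{-1}\log\|F(t)\|$. Let $\mathrm{pr}_X\colon H(X)\to H(X)/\mathbb C\widehat\Gamma_X$ be the projection.

**Lemma 1.** Let $R\subset H(X)$ be a graded unital $\star_\tau$-subalgebra, defined over $\mathbb R$ as a subspace. Suppose that it contains $c_1$ and $\widehat\Gamma_X$ and is preserved by $P$. Put $T=T_X(\tau)$.

(a) We have $\operatorname{rate}(P|_R)=T$.

(b) Let $\tau$ be real. Then $\operatorname{rate}(\mathrm{pr}_XP|_R)<T$ if and only if $T$ is a simple rightmost eigenvalue of $K|_R$ and $e^{Tt}s_X$ grows at most polynomially.

(c) If $X$ satisfies Gamma I at $\tau$, then $G_X(\tau;t)=Ct^{-n/2}e^{Tt}(1+O(1/t))$ with $C\neq0$, uniformly in a sector about the positive axis.

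*Proof.* A polynomial that kills $c_1$ in the algebra $R$ kills $K$. So $K|_R$ and $K$ have the same set of eigenvalues.

Perron's theorem on asymptotically constant systems [Ha, Ch. X] applies to (2.2). It says that the $\xi\in R^*$ with $\operatorname{rate}(\xi P|_R)<b$ form a subspace, whose dimension is the number of eigenvalues of $K|_R$ of real part less than $b$, counted with multiplicity. This proves (a). For real $\tau$ it also shows that
$$W=\{\xi\in R^*:\operatorname{rate}(\xi P|_R)<T\}$$
is a hyperplane exactly when $T$ is a simple rightmost eigenvalue on $R$.

Assume that this is so. Let $\mathbf e\in R$ be the corresponding idempotent and $\chi\colon R\to\mathbb C$ the corresponding character. In a sector about the positive axis the system splits off a rank one block [Wa, Theorem 12.2]; compare [GGI, §3.2]. So there is $\alpha\neq0$ in $R$ such that $e^{Tt}P^{-1}\alpha$ has polynomial growth and
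$$P|_R=t^{\nu}e^{Tt}\big(\alpha\otimes\chi+O(1/t)\big),\qquad\nu=-\chi(\mu\mathbf e).$$
If $e^{Tt}P^{-1}\beta$ has polynomial growth and $\xi\in W$, then $\xi(\beta)=(\xi P)(P^{-1}\beta)\to0$. So these $\beta$ form exactly the line annihilated by $W$. This proves (b).

For $R=H(X)$ we have $\nu=0$, because $K$ is symmetric and $\mu$ is antisymmetric for the Poincaré pairing. Since $\chi(1)=1$, part (c) follows. ∎

Compatibility of the two equations (2.2) gives $\partial_DK=(D\star)+[D\star,\mu]$. Suppose that $T$ is a simple rightmost eigenvalue on $R$, and that $R$ remains a subalgebra as $\tau$ moves in a real direction $D\in R$. First order perturbation theory then gives
$$\partial_DT=\chi\big((\partial_DK)\mathbf e\big)=\chi(D).\tag{2.5}$$

## 3. Proof of Theorem E

### 3.1. Positivity

Let $d\neq0$ and $k=c_1\cdot d$. The non-free rational curves of anticanonical degree at most $k$ lie in a proper closed subset $Z\subset X$ [Ko, II.3]. They include all rational curves of anticanonical degree one. Fix $x\notin Z$ and an embedding $X\subset\mathbb P^N$, in which $d$ has degree $\delta$.

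Let $\mathcal G\subset\overline M_{0,0}(X\times\mathbb P^1,(d,1))$ consist of the maps that have no vertical component over $\infty$ and pass through $(x,\infty)$. Gysin pullback along $x\to X$ gives $\mathcal G$ a virtual class of dimension $k$, equivariant for the rotation of $\mathbb P^1$. The fixed locus is $\mathrm{ev}^{-1}(x)\subset\overline M_{0,1}(X,d)$, with normal Euler class $z(z-\psi)$. So virtual localization gives
$$\int_{[\mathcal G]^{\rm vir}}1=G_d\,z^{-k}.$$

Givental's morphism to the quasimap space [Gi1] restricts to a proper equivariant morphism $\varphi\colon\mathcal G\to\mathbb A$. Here $\mathbb A$ is the affine space of $(N+1)$-tuples of polynomials of degree at most $\delta$, with top coefficient a fixed lift of $x$. All its weights are positive. Suppose a map has horizontal component $f$, and vertical trees of degrees $\delta_1,\dots,\delta_m$ over points $\zeta_1,\dots,\zeta_m$. Then $\varphi$ sends it to $f(\zeta)\prod_i(\zeta-\zeta_i)^{\delta_i}$.

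Let $k_0$ be the anticanonical degree of $f$, and $k_i$ that of the $i$th tree. Since $f(\infty)=x$, the map $f$ is constant or free. So it moves in a smooth family of dimension $k_0$. If $k_i=1$, then $\zeta_i$ lies in the finite set $f^{-1}(Z)$. In every case, therefore, $\zeta_i$ contributes at most $k_i-1$ parameters. The maps with $m$ trees thus have image of dimension at most $k-m$.

The open locus $U$ where $m=0$ is unobstructed of dimension $k$, and $\varphi$ is injective on it. Hence $\varphi_*[\mathcal G]^{\rm vir}=[\overline{\varphi(U)}]$.

The equivariant integral of $1$ over a $k$-dimensional invariant subvariety of $\mathbb A$ is a positive multiple of $z^{-k}$. Indeed, that multiple is the leading coefficient of the Hilbert series at its pole at $1$. So $G_d\ge0$.

### 3.2. The conifold value

Let $\xi$ denote the $H^0$-component, and put $y(t)=t^{-n/2}\xi P(0;t)$. By (2.2), the covector $\hat y(\lambda)=\int_1^\infty y(t)e^{-\lambda t}dt$ satisfies
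$$\hat y'(\lambda)\,(\lambda-K)=\hat y(\lambda)\,(\mu+n/2-1)-e^{-\lambda}y|_{t=1}.$$
So it continues analytically along every path that avoids the spectrum of $K$. Its value on $1\in H(X)$ differs from $\sum_kk!\langle \mathrm{pt},J_k\rangle\lambda^{-k-1}$ by an entire function. By §3.1 and Pringsheim's theorem, this series is singular at $\lambda=T_{\rm con}(X)$. (If $T_{\rm con}(X)=0$, use Liouville's theorem.) So $T_{\rm con}(X)$ is an eigenvalue.

Positivity also gives
$$T_{\rm con}(X)=\operatorname{rate}G_X(0;\cdot).\tag{3.1}$$

### 3.3. Gamma conjecture I′

Put $T=T_X(0)$, which is positive by Property $\mathcal O$. If $c_1\cap\alpha=0$, then $g_\alpha(t)=\langle\alpha,J_X(t)\rangle=\sum_k\langle\alpha,J_k\rangle t^k$ is an entire function of $t^r$.

Its rate on the ray $\arg t=\phi$ is at most $T_X(i\phi c_1)$. By (2.1) and Property $\mathcal O$, this is less than $T$ unless $e^{ir\phi}=1$. By (2.3), these bounds persist, with arbitrarily small loss, on small sectors about the rays.

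Suppose $\langle\alpha,\widehat\Gamma_X\rangle=0$. Lemma 1(b), (2.3) and the $r$-fold symmetry give a rate less than $T$ near the remaining rays as well. By compactness, $|g_\alpha(t)|\le Ce^{T'|t|}$ with $0<T'<T$. Cauchy's inequality gives
$$k!\,|\langle\alpha,J_k\rangle|=O(\sqrt k\,T'^k).$$

For $\alpha=\mathrm{pt}$ and $r\mid k$, compute the $k$th coefficient by integrating over $|t|=k/T$. The part outside small sectors about the $r$ rays $e^{ir\phi}=1$ is exponentially negligible. Inside them, Lemma 1(c) and Laplace's method give
$$k!\,\langle \mathrm{pt},J_k\rangle\sim rC\,(k/T)^{-n/2}\,T^k,\qquad C\ne0 .$$
For general $\alpha$, apply the first estimate to $\alpha-\langle\alpha,\widehat\Gamma_X\rangle\mathrm{pt}$ and divide by the second. This proves Theorem E. ∎

## 4. Proof of Theorem A

In §§4.1–4.3 we take $l=1$ and write $L=L_1$. Kodaira vanishing gives $H^1(X,L^{-1})=0$, so $Y$ is connected. Put $R=\iota^*H(X)$.

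### 4.1. Quantum Lefschetz

On genus zero stable maps $f\colon C\to X$, the spaces $H^0(C,f^*L)$ form a vector bundle $E$. Define $M^{\rm tw}$ and $\star^{\rm tw}$ like $M_X$ and $\star$, inserting the Euler class of $\ker(E\to\mathrm{ev}^*L)$, with evaluation at the output marking. By [KKP] and [Ir2, §2],
$$z\partial_DM^{\rm tw}=M^{\rm tw}(D\star^{\rm tw}),\qquad\iota^*M^{\rm tw}=M_Y\iota^*,\qquad\iota^*(\alpha\star^{\rm tw}\beta)=\iota^*\alpha\star\iota^*\beta .$$
So Lemma 1 applies to $R\subset H(Y)$. Put
$$I(\tau,z)=e^{\tau/z}\sum_de^{\tau\cdot d}\prod_{m=1}^{L\cdot d}(L+mz)\,M_d(z).$$

Coates and Givental [CG, Theorem 2] prove that this hypergeometric modification, applied to the big $J$-function, lies on the twisted Lagrangian cone. The columns of $I$ are first derivatives of that family, so they are tangent to the cone.

Since $A$ is ample, homogeneity gives $I1=1+(\tau+c(\tau))/z+O(z^{-2})$. So the point of the cone in question is the twisted $J$-function at $\tau+c(\tau)$. Its tangent space is spanned over $\mathbb C[z]$ by the columns of $e^{c(\tau)/z}M^{\rm tw}(\tau,z)$. Therefore, in the non-equivariant limit,
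$$I(\tau,z)=e^{c(\tau)/z}M^{\rm tw}(\tau,z)B(\tau,z),\qquad B=\mathrm{id}+\sum_{d\ne0}e^{\tau\cdot d}B_d(z),\qquad B1=1.\tag{4.1}$$
Each $B_d$ is polynomial in $z$ and homogeneous of degree $-A\cdot d$, so it strictly lowers cohomological degree. Thus the sum is finite, and $B^{-1}$ is also polynomial. In particular,
$$G_Y(\tau;t)=e^{-c(\tau)t}\sum_d(L\cdot d)!\,G_d\,e^{\tau\cdot d}t^{A\cdot d}.\tag{4.2}$$

### 4.2. Classes that do not come from $X$

**Lemma 2.** Put $\Sigma=L+(\partial_Lc)(\tau)\cdot1$. Then:

(a) $\Sigma\star_\tau H(Y)\subset R$;

(b) $\Sigma\star^{\rm tw}_\tau\alpha=0$ for every $\alpha\in\ker\iota^*$.

*Proof.* Let $\tilde X=X\times\mathbb P^1$ and $\tilde L=L\boxtimes\mathcal O(1)$. Let
$$N_d\subset\overline M_{0,4}(\tilde X,(d,1))$$
be the locus where the markings $p_1,p_3,p_4$ lie over $0,1,\infty$, with the Gysin virtual class. Let $b\colon N_d\to\mathbb P^1$ record the position of $p_2$. The analogous locus in $\overline M_{0,4}(\mathbb P^1,1)$ is a $\mathbb P^1$ that maps isomorphically to $\overline M_{0,4}$. So $b$ is also the stabilization morphism to $\overline M_{0,4}$.

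Take the section of $\tilde L$ with divisor $Y\times\mathbb P^1+X\times\{\infty\}$. It induces a section of the bundle $\tilde E$ with fibres $H^0(C,f^*\tilde L)$. Over $b\ne\infty$, the zero locus maps properly to $Y\times Y\times\mathbb A^1$ by $(\mathrm{ev}_1,\mathrm{ev}_2,b)$. Push forward the localized Euler class of $\tilde E$, capped with the virtual class. By homotopy invariance, its restriction $\Theta_d$ to $Y\times Y\times\{b\}$ does not depend on $b$. We compute it at two values.

*At $b=2$.* The path from $p_1$ to $p_2$ contains the horizontal component, on which $\tilde L$ has positive degree. On all other components $\tilde L$ has nonnegative degree. So evaluation $\tilde E\to\mathrm{ev}_1^*L\oplus\mathrm{ev}_2^*L$ is surjective. Let $E''$ be its kernel. Multiplicativity of localized Euler classes gives
$$\Theta_d=(\iota\times\iota)^*(\mathrm{ev}_1,\mathrm{ev}_2)_*\big(\mathrm{eu}(E'')\cap[N_d|_{b=2}]^{\rm vir}\big).$$
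So the correspondence $\Theta_d$ maps $H(Y)$ into $R$.

*At $b=0$.* Apply the splitting axiom [Be] at the boundary point $12|34$ of $\overline M_{0,4}$. Since $p_3$ and $p_4$ lie over different points, their side $C''$ contains the horizontal component. The other side $C'$ is a three-pointed stable map to $X\times\{0\}$. Writing $\bullet$ for the node, we have an exact sequence
$$0\to H^0(C'',f^*\tilde L(-\bullet))\to\tilde E\to H^0(C',f^*L)\to0 .$$
By [KKP], the localized Euler class of the quotient gives the virtual class of three-pointed maps to $Y$. Remove $p_3$ and $p_4$ by the divisor equation. We find that $\sum_de^{\tau\cdot d}\Theta_d$ acts as quantum multiplication by $\sum_de^{\tau\cdot d}\Sigma_d$, where
$$\Sigma_d=\mathrm{ev}_*\Big(\mathrm{eu}\big(\ker(\tilde E\to\mathrm{ev}^*\tilde L)\big)\cap[\overline M_{0,1}(\tilde X,(d,1))]^{\rm vir}\Big)\Big|_{X\times\{0\}} .$$

*Computation of $\Sigma_d$.* This class has degree $1-A\cdot d$, so it vanishes if $A\cdot d\ge2$. For $d=0$, the moduli space is $\tilde X$ and the kernel is $L\boxtimes\mathcal O(-1)$. So $\Sigma_0=L$.

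Let $A\cdot d=1$, and let $p$ be the Novikov variable of $\mathbb P^1$. Then $\Sigma_d$ is the coefficient of $e^{\tau\cdot d}p$ in the $H^0$-component of the twisted $J$-function of $(\tilde X,\tilde L)$ at $z=1$. Formula (4.1) applies to this pair, because $\tilde L$ is nef and $c_1(\tilde X)-\tilde L$ is ample. It shows that this component is
$$e^{-c(\tau)-p}\sum_{d,k}\frac{(L\cdot d+k)!}{(k!)^2}\,G_d\,e^{\tau\cdot d}p^k .$$
The coefficient of $p$ is $e^{-c(\tau)}\sum_d(L\cdot d)\,(L\cdot d)!\,G_de^{\tau\cdot d}$. Hence $\Sigma_d=(L\cdot d)(L\cdot d)!\,G_d$ when $A\cdot d=1$. So $\sum_de^{\tau\cdot d}\Sigma_d=\Sigma$, which proves (a).

For (b), repeat the comparison with the ordinary Euler class of $\ker(\tilde E\to\mathrm{ev}_2^*\tilde L)$, pushed forward to $X\times X$. At $b=0$ we obtain $\Sigma\star^{\rm tw}$. At $b=2$ the Euler class is $\mathrm{ev}_1^*L\cdot\mathrm{eu}(E'')$, so the operator factors through $\alpha\mapsto L\cup\alpha=\iota_*\iota^*\alpha$. ∎

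### 4.3. Hypersurfaces

We have $\Gamma(1+L)\prod_{m=1}^k(L+m)=\int_0^\infty s^{L+k}e^{-s}ds$. Use this in (4.1) at $(\tau+A\log t,1)$, and substitute $s=tu$. By homogeneity of $B$,
$$t^{-1/2}e^{c(\tau)t}\,P_Y(\tau;t)\,\iota^*B(\tau,1/t)=\frac1{\Gamma(1+L)}\,\iota^*\!\int_0^\infty P_X(\tau_u;t)\,e^{-tu}\,du .\tag{4.3}$$

**Step 1: the upper bound.** Fix $u_0\in[0,\infty)$ and $\epsilon>0$. The initial value $P_X(\tau_u;1)$ is $u^L$ times an entire function of $u$. Compare the first equation of (2.2) with the constant system given by $K_X(\tau_{u_0})$. Gronwall's inequality gives, for $u$ near $u_0$ and $t\ge1$,
$$\|P_X(\tau_u;t)\|e^{-tu}\le C(1+|\log u|)^n\,e^{(\Phi_\tau(u_0)+\epsilon)t}.\tag{4.4}$$
By (2.4), the rate of the integral over $[u_1,\infty)$ tends to $-\infty$ as $u_1\to\infty$. By compactness, the right side of (4.3) has rate at most $\max\Phi_\tau$. Since $B^{-1}$ is polynomial, Lemma 1(a) gives part (1).

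Now assume the hypothesis of (2).

**Step 2: a strict bound modulo the Gamma class.** We have $\widehat\Gamma_Y=\iota^*\widehat\Gamma_X/\Gamma(1+L)$. So $\mathrm{pr}_Y\circ\Gamma(1+L)^{-1}\iota^*$ factors through $\mathrm{pr}_X$.

Near a maximum point of $\Phi_\tau$, Lemma 1(b) and (2.3) bound $\mathrm{pr}_XP_X(\tau_u;t)e^{-tu}$ uniformly, with a rate strictly less than $\max\Phi_\tau$. Near any other point, (4.4) gives such a bound. By compactness,
$$\operatorname{rate}(\mathrm{pr}_YP_Y|_R)<\max\Phi_\tau-c(\tau).\tag{4.5}$$

**Step 3: the lower bound.** Let $u_*>0$ be a maximum point and let $\sigma\in\mathbb R$. Use $k!\ge s^ke^{-s}$ with $s=tu_*e^{-\sigma}$ in (4.2). Since $G_d\ge0$,
$$e^{c(\tau+\sigma L)t}\,G_Y(\tau+\sigma L;t)\ge\exp(-tu_*e^{-\sigma})\,G_X(\tau_{u_*};t).$$
By Lemma 1(a) and (c),
$$T_Y(\tau+\sigma L)+c(\tau+\sigma L)\ge T_X(\tau_{u_*})-u_*e^{-\sigma}.\tag{4.6}$$
By Step 1, equality holds at $\sigma=0$. So $T_Y(\tau)=\max\Phi_\tau-c(\tau)$. Now (4.5) and Lemma 1(b) show that $T_Y(\tau)$ is a simple rightmost eigenvalue on $R$, and that $e^{T_Y(\tau)t}s_Y$ has polynomial growth.

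**Step 4: simplicity on $H(Y)$.** Let $\mathbf e\in R$ and $\chi$ be the idempotent and character belonging to $T_Y(\tau)$. Both sides of (4.6) are differentiable near $\sigma=0$ and agree at $0$, so their derivatives at $0$ agree. By (2.5),
$$\chi(\Sigma)=\chi(L)+\partial_Lc=u_*\ne0 .$$
Hence $\mathbf e=u_*^{-1}\,\mathbf e\star\Sigma$, and Lemma 2(a) gives
$$\mathbf e\star H(Y)=\mathbf e\star\Sigma\star H(Y)\subset\mathbf e\star R=\mathbb C\mathbf e .$$
The element $c_1(Y)-T_Y(\tau)$ is invertible in $(1-\mathbf e)\star R$, so it acts invertibly on $(1-\mathbf e)\star H(Y)$. Thus $T_Y(\tau)$ has multiplicity one on $H(Y)$. The sets of eigenvalues on $R$ and $H(Y)$ agree, so it is rightmost. This proves (2) for $l=1$.

### 4.4. Complete intersections

We use induction on $l$. By Bertini's theorem and deformation invariance, we may assume that the first $l-1$ equations cut out a smooth $Y'\supset Y$. It is Fano, with $c_1(Y')=A+L_l$.

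Let $c'$ and $c''$ be the functions $c$ for $Y'\subset X$ and $Y\subset Y'$. An effective class with $(A+L_l)\cdot d=1$ has $L_l\cdot d=0$. So $c'$ is invariant under translation by multiples of $L_l$. Iterating (4.2) therefore gives
$$G_Y(\tau;t)=e^{-(c'+c'')(\tau)t}\sum_dG_d\,e^{\tau\cdot d}t^{A\cdot d}\prod_j(L_j\cdot d)! .\tag{4.7}$$
A quantum period has no linear term in $t$, so $c'+c''=c$.

Put $\Psi(v)=T_{Y'}(\tau+L_l\log v)-v$. By induction for $v>0$, and by continuity for $v=0$,
$$\Psi(v)+\operatorname{Re}c'(\tau)\le\max_{u'}\Phi_\tau(u',v).\tag{4.8}$$
Together with the hypersurface case, this proves (1).

Assume the hypothesis of (2), and let $(u',v)$ maximize $\Phi_\tau$. Every maximum point of $\Phi_\tau(\cdot,v)$ gives a maximum point of $\Phi_\tau$. By induction, $Y'$ satisfies Gamma I at $\tau+L_l\log v$, and (4.8) is an equality at $v$. It follows that the maximum points of $\Psi$ are exactly the last coordinates of maximum points of $\Phi_\tau$. The hypersurface case applied to $Y\subset Y'$ now proves (2).

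For (3), suppose first that some $u_j=0$. Since $L_j$ is ample, $K_X(\tau_u)$ is the nilpotent operator $c_1\cup$, so $\Phi_\tau(u)\le0$. Next, $G_X\ge1$ and Lemma 1(c) give $T_X(\tau)>0$. For $u=(s,\dots,s)$ with $0<s\le1$, positivity gives $G_X(\tau_u;t)\ge G_X(\tau;s^\theta t)$. Hence
$$\Phi_\tau(u)\ge s^\theta T_X(\tau)-ls>0$$
for small $s$. So no maximum point lies on the boundary. ∎

## 5. Proof of Theorem B

**(1)** Put $\tau=h\log q$ and $\vartheta=zq\partial_q$. Write $h\star_\tau=U(q)=\sum_kq^kU_k$ on $H(X)$. Comparing coefficients in $\vartheta M_X=M_XU(q)$ gives
$$\vartheta I=\sum_kq^k\prod_{m=1}^{ak}(a\vartheta+mz)\,I\,U_k .$$
Substitute (4.1), in which $c(\tau)=c_0q$. This replaces $I$ by $B$, and $\vartheta$ by $\vartheta+(h\star^{\rm tw})+c_0q$. Now set $z=0$ and $q=1$. With $\Lambda=B^{-1}\big((h\star^{\rm tw})+c_0\big)B$ at these values, we obtain
$$\Lambda=\sum_k(a\Lambda)^{ak}U_k .$$
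So the matrix polynomial $x-U((ax)^a)$ is divisible on the left by $x-\Lambda$. By homogeneity, $\det(x-U(q))=x^m\prod_k(x^r-q\nu_k)$. Hence $\det(x-\Lambda)$ divides
$$x^m\prod_k\big(x^r-(ax)^a\nu_k\big).$$
Both polynomials are monic of degree $\dim H(X)$, so they are equal.

Here $\Sigma=a(h+c_0)$. By Lemma 2, multiplication by $h+c_0$ is zero on $\ker\iota^*$ and on $H(Y)/R$. So its characteristic polynomial on $H(Y)$ agrees with $\det(x-\Lambda)$ up to a power of $x$. This proves (1).

**(2)** By rescaling $t$, Gamma I at $0$ is equivalent to Gamma I at every point of $\mathbb Rc_1$. So Theorem A applies, with $\Phi_0(u)=T_X(0)u^{a/r}-u$. Its maximum gives the stated formula.

**(3)** Property $\mathcal O$ says that one $\nu_k$ is positive and that all the others have smaller modulus. By (1), the eigenvalues of $K_Y(0)$ of largest modulus are simple, and they are a positive number times the $(r-a)$th roots of unity. Since $r-a$ divides the index of $Y$, Property $\mathcal O$ follows.

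**(4)** Here $r=2$ and $a=1$. The toric divisors of $X'=\mathbb P_{\mathbb P^4}(\mathcal O\oplus\mathcal O(3))$ have classes $x$ (five times), $\xi$ and $\xi-3x$. So $c_1(X')=2(x+\xi)$. The quantum relations [Gi2] at $\tau=0$ are
$$x^5=(\xi-3x)^3,\qquad\xi(\xi-3x)=1 .$$
Their ten solutions are $x=w^3$, $\xi=w^{-5}$, where $v=w^2$ satisfies $v^5+3v^4=1$. At these points $(x+\xi)^2=v^3(v+4)^2$. The rounded values are:

| $v$ | $0.7201$ | $-2.9874$ | $-0.8233$ | $0.0453\pm0.7501i$ |
|---|---|---|---|---|
| $(x+\xi)^2$ | $8.317$ | $-27.336$ | $-5.631$ | modulus $7.182$ |

The eigenvalues of $h\star_0$ on $H(X)$ are the values of $x+\xi$ plus $0,\pm2,\pm4$. The first two columns give eigenvalues
$$\lambda_0\approx4+2.884,\qquad\lambda_1\approx4+5.228\,i,$$
with $\lambda_0^2\approx47.39$ and $|\lambda_1|^2\approx43.34$. The table shows that $\pm\lambda_0$ are simple and that all other eigenvalues have smaller modulus. So $X$ has Property $\mathcal O$. The eigenvalue $\lambda_0$ comes from the positive critical point of the mirror, so $X$ satisfies Gamma conjecture I by [GI, Theorem 6.3].

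On a toric Fano manifold with toric divisors $D_i$, we have $G_d=1/\prod_i(D_i\cdot d)!$ if all $D_i\cdot d\ge0$, and $G_d=0$ otherwise [Gi2]. So $c_0$ is the number of pairs of opposite rays, which is $5$.

By (1) and (2), $T_Y(0)=\lambda_0^2-5\approx42.39$, while $K_Y(0)$ has the eigenvalue $\lambda_1^2-5$, of modulus approximately $44.90$. The spectral radius therefore exceeds the real part of every eigenvalue, so it is not an eigenvalue. ∎

## 6. Proof of Theorem C

In the Schubert basis, the quantum structure constants of $X$ are polynomials in the $e^{\tau\cdot d}$ with nonnegative coefficients. The matrix $K_X(0)$ is irreducible [CL], and $X$ satisfies Gamma I at $0$ [Ch]. Both statements pass from simple groups to products by the Künneth formula.

The zero pattern of $K_X(\tau)$ is the same for all real $\tau$. By the Perron–Frobenius theorem, $T_X(\tau)$ is a simple rightmost eigenvalue, and its character $\chi_\tau$ is positive on every Schubert class. By (2.3), the hyperplane $W$ in Lemma 1 is locally constant in $\tau$. So $X$ satisfies Gamma I at every real $\tau$. This is an instance of the global Gamma-I theorem of [HKLSu].

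### 6.1. Gamma I

By Theorem A, it suffices to show that a boundary point $u^0$ cannot maximize $\Phi_\tau$. Put
$$S=\{j:u^0_j=0\},\quad L=\sum_{j\in S}L_j,\quad\tau'=\tau+\sum_{j\notin S}L_j\log u^0_j,\quad f(s)=T_X(\tau'+L\log s).$$
By (2.5), $sf'(s)=\chi_{\tau'+L\log s}(L)$. This number is the spectral radius of the nonnegative matrix $L\star_{\tau'+L\log s}$, because the character is a positive left eigenvector.

For $0<s\le1$, that matrix dominates $L\star_{\tau'+\theta c_1\log s}$ entry by entry. By (2.1), the latter is conjugate to $s^\theta L\star_{\tau'}$. Hence $sf'(s)\ge s^\theta\chi_{\tau'}(L)$, where $\chi_{\tau'}(L)>0$. For small $s>0$ we get
$$f(s)-f(0)\ge\theta^{-1}\chi_{\tau'}(L)\,s^\theta>|S|\,s .$$
So $u^0$ is not a maximum point.

### 6.2. Property $\mathcal O$ when $c_0=0$

Write $0_u=\sum_jL_j\log u_j$. For real $\phi$, the entries of $K_X(i\phi A+0_u)$ are bounded in modulus by those of $K_X(0_u)$. So $\Phi_{i\phi A}\le\Phi_0$. By (2.1) for $Y$ and Theorem A, every eigenvalue $\lambda$ of $K_Y(0)$ satisfies
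$$\operatorname{Re}(e^{i\phi}\lambda)\le\max\Phi_{i\phi A}\le\max\Phi_0=T_Y(0).$$
Thus $T_Y(0)$ is the spectral radius.

Suppose that $e^{-i\phi}T_Y(0)$ is an eigenvalue. Then $\Phi_{i\phi A}(u)=\Phi_0(u)$ at some maximum point $u$ of $\Phi_0$, which is interior by §6.1. So the Perron root of $K_X(0_u)$ is an eigenvalue of $K_X(i\phi A+0_u)$. By Wielandt's theorem, these two matrices are conjugate by a diagonal matrix.

They share the entries of $c_1\cup$, and these entries connect all Schubert classes. So the diagonal matrix is scalar and the two matrices are equal. By positivity, $e^{i\phi A\cdot d}=1$ for every $d$ that contributes to $c_1\star$.

Each Schubert curve class $d$ contributes. Its curves are lines in the minimal embedding, so $\overline M_{0,2}(X,d)\to X\times X$ is generically injective. These classes generate $H_2(X,\mathbb Z)$, so $\phi A\in2\pi H^2(X,\mathbb Z)$. Restricting to $Y$ shows that the order of $e^{i\phi}$ divides the index of $Y$. This is Property $\mathcal O$.

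### 6.3. Property $\mathcal O$ in Picard rank one

Let $h$ be the ample generator, with $c_1(X)=rh$ and $L_j=a_jh$. By §6.2 we may assume $A=h$.

Let $g$ be $G_d$ for the class $d$ of a line. It is the degree of the variety of lines through a point, so $g=\langle h^{r-1},\mathrm{pt}\rangle_{0,2,d}>0$. Put $\Delta=\prod_ja_j^{a_j}$. Then $c_0=g\prod_ja_j!\le\Delta g$.

Apply Theorem B(1) repeatedly. Every eigenvalue of $K_Y(0)$ is either $-c_0$ or $\Delta\lambda^r-c_0$, where $\lambda\neq0$ is an eigenvalue of $h\star_0$ on $H(X)$. With $\chi=\chi_0$, we have $T_Y(0)=\Delta\chi(h)^r-c_0$.

If $n\le r$, then $X$ is a projective space or a quadric. We may regard $Y$ as a complete intersection in projective space, and so assume $g=\lambda^r=1$. Then $2c_0<\Delta$, which gives Property $\mathcal O$, unless $Y$ is a conic. A conic is $\mathbb P^1$ and has Property $\mathcal O$.

Now let $n>r$, and let $h^k$ denote cup powers. For degree reasons,
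$$h^{\star r}=h^r+g,\qquad h^r\star h=h^{r+1}+g'h$$
for some number $g'$. Let $F$ be the variety of lines on $X$, inside the Grassmannian of lines of the ambient projective space, and let $\sigma$ denote Schubert classes of that Grassmannian. Then
$$(g'-g)\deg X=\int_F(\sigma_{n-2}\sigma_{r-1}-\sigma_{n-1}\sigma_{r-2})=\int_F\sigma_{n-2,\,r-1}\ge0 .$$
Since $\chi(h^{r+1})>0$, it follows that $\chi(h^r)>g'\ge g$. Consequently
$$c_0\le\Delta g<\Delta\chi(h^r)\le T_Y(0).$$

Let $V$ be the span of the Schubert classes of degree $1$ modulo $r$. The operator $h\star$ is irreducible and raises degree by one modulo $r$. So $h^r\star=(h\star)^r-g$ is nonnegative and irreducible on $V$. It has the positive diagonal entry $g'$, so it is primitive.

A character taking the value $\lambda\ne0$ on $h$ restricts to a left eigenvector on $V$, with eigenvalue $\lambda^r-g$. Therefore $|\lambda^r-g|<\chi(h^r)$ whenever $\lambda^r\ne\chi(h)^r$. For such $\lambda$,
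$$|\Delta\lambda^r-c_0|<\Delta\chi(h^r)+(\Delta g-c_0)=T_Y(0).$$
This proves Property $\mathcal O$. In both §6.2 and §6.3, Gamma conjecture I′ follows from Theorem E(2). ∎

## 7. Proof of Theorem D

Let $b_1,\dots,b_m$ be the primitive generators of the rays of $X$, with divisors $D_1,\dots,D_m$. Put $L_0=A$.

### 7.1. A real substitute for a nef partition

Choose invariant divisors representing $L_0,\dots,L_l$ whose sum is $\sum D_i$. They are nef, so the anticanonical polytope is the Minkowski sum of their polytopes. Its interior point $0$ is a sum of relative interior points of the summands. Translating each summand by the corresponding point gives real numbers $a_{ji}$ with
$$L_j=\sum_ia_{ji}D_i,\qquad a_{ji}\ge0,\qquad a_{0i}>0,\qquad\sum_{j=0}^la_{ji}=1 .$$
For $u\in[0,\infty)^l$, with $0^0=1$, put
$$V(u)=\inf_{x\in\mathbb R^n}\sum_i\Big(\prod_{j\ge1}u_j^{a_{ji}}\Big)e^{\langle b_i,x\rangle}.$$
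Choose $m_i>0$ with $\sum m_i=1$ and $\sum m_ib_i=0$. The weighted arithmetic–geometric mean inequality gives
$$V(u)\ge\prod_ju_j^{\kappa_j},\qquad\kappa_j=\sum_im_ia_{ji}>0 .\tag{7.1}$$

The function $V(u)-\sum u_j$ is upper semicontinuous and tends to $-\infty$ at infinity. Let $T_0$ be its maximum.

The maximum is not attained on the boundary. To see this, replace the zero coordinates of a boundary point by $s$, and put $\beta=\max_i(1-a_{0i})<1$. Along this ray $V$ is a concave function of $s^\beta$, and it is unbounded by (7.1). So for small $s$ it increases by at least a positive multiple of $s^\beta$, which exceeds $ls$. Fix a maximum point $u^*\in(0,\infty)^l$.

### 7.2. The conifold value

For $u\in(0,\infty)^l$, let $w_i>0$ be the summands of $V(u)$ at the minimizing $x$. Then $\sum w_ib_i=0$. The toric formula for $G_d$ gives
$$G_X(0_u;t)=\sum_{k\in\mathbb N^m,\ \sum k_ib_i=0}\ \prod_i\frac{(tw_i)^{k_i}}{k_i!}\le e^{tV(u)} .$$
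By Stirling's formula, a term with $k=tw+O(1)$ equals $e^{tV(u)+O(\log t)}$. So $G_X(0_u;\cdot)$ has rate $V(u)$. By (4.7),
$$e^{c_0t}G_Y(0;t)=t^l\int_{(0,\infty)^l}e^{-t\sum u_j}G_X(0_u;t)\,du .$$
The upper bound on $G_X$ shows that this has rate at most $T_0$. As in Step 3 of §4.3, it is at least $e^{-t\sum u_j^*}G_X(0_{u^*};t)$. By (3.1),
$$T_{\rm con}(Y)=T_0-c_0 .\tag{7.2}$$

### 7.3. Decay of the flat section

Put $Z_X(\tau)=\int_X\widehat\Gamma_X\cup M_X(\tau,-1)1$, and define $Z_Y$ in the same way. Iritani's theorem [Ir1, §4.3] states that, for real $\tau_i$,
$$Z_X\Big(\sum_i\tau_iD_i\Big)=\int_{\mathbb R^n}\exp\Big(-\sum_ie^{\tau_i+\langle b_i,x\rangle}\Big)dx .\tag{7.3}$$
By analyticity this holds for $|\operatorname{Im}\tau_i|<\pi/2$.

Quantum Lefschetz [CG] at $z=-1$ reads
$$e^{-c(\tau)}M_Y(\tau,-1)1=\iota^*e^{-\tau}\sum_de^{\tau\cdot d}\prod_j\prod_{k=1}^{L_j\cdot d}(L_j-k)\,M_d(-1)1 .$$
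On a Hankel contour,
$$\frac1{2\pi i}\int e^ss^{k-L}\,ds=\frac{L(L-1)\cdots(L-k)}{\Gamma(1+L)} .$$
Integrating termwise, which (2.4) permits, we obtain
$$e^{-c(\tau)}Z_Y(\tau)=\frac1{(2\pi i)^l}\int e^{\sum s_j}\,Z_X\Big(\tau+\sum_jL_j\log s_j\Big)\,ds .\tag{7.4}$$

Let $|\arg t|\le\pi/2-\epsilon$ and $\rho=\operatorname{Re}t\ge1$. Take $\tau=A\log t+\eta$, with $\eta$ small and real. For $s_j$ use the two rays from $\rho u_j^*$ in the directions $\pm(\pi/2+\delta)$.

Because $a_{0i}>0$, for small $\delta\geq 0$ all the monomials $t^{a_{0i}}\prod_js_j^{a_{ji}}$ lie in a fixed closed subsector of the right half-plane. So (7.3) applies along the whole contour. At $\eta=0$ its exponent is $-f$, where
$$f=\sum_it^{a_{0i}}\prod_js_j^{a_{ji}}\,e^{\langle b_i,x\rangle}.$$
The real part of $f$ is at least a fixed positive multiple of the sum of the moduli of its terms. The $|s_j|$ are bounded below, and the $b_i$ span $\mathbb R^n$ positively. By (7.1), $\operatorname{Re}f$ therefore dominates a positive multiple of $\prod_j|s_j|^{\kappa_j}+e^{\epsilon'|x|}$, for some $\epsilon'>0$. By dominated convergence, we may let $\delta\to0$ and differentiate in $\eta$ under the integral.

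Now $s_j=\rho(u_j^*+iy_j)$ with $y_j\in\mathbb R$. Write $f=\rho F(x,y)$, where $F$ depends on $t$ only through $\arg t$. Concavity of $\log\cos$ gives
$$\operatorname{Re}\prod_jz_j^{a_j}\ge\prod_j(\operatorname{Re}z_j)^{a_j}\qquad\text{if }\operatorname{Re}z_j>0,\ a_j\ge0,\ \sum_j a_j=1 .$$
Hence $\operatorname{Re}F\ge V(u^*)$, and
$$\big|e^{\sum s_j-f}\big|\le e^{-\rho T_0}\,e^{V(u^*)}\,e^{-\operatorname{Re}F}.$$
A derivative of order $k$ in $\eta$ inserts a factor $O((1+\rho\operatorname{Re}F)^k)$. The function $(1+\operatorname{Re}F)^ke^{-\operatorname{Re}F}$ is integrable in $(x,y)$, uniformly in $\arg t$. By (7.2) and (7.4), every derivative of $Z_Y$ along $H^2(X)$, evaluated at $A\log t$, is
$$O\big(|t|^N\,|e^{-T_{\rm con}(Y)t}|\big)\quad\text{for some }N.\tag{7.5}$$

It remains to pass from $Z_Y$ to the flat section. Put $R=\iota^*H(X)$ and $y(\tau)=M_Y(\tau,1)^{-1}\widehat\Gamma_Y\in R$. Then $Z_Y=(y,1)$ and $\partial_Dy=-D\star y$. So
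$$(-1)^k\partial_{D_{i_1}}\cdots\partial_{D_{i_k}}Z_Y=(y,\ D_{i_1}\cdots D_{i_k}+\gamma),$$
where $\gamma\in R$ has degree less than $k$ and is polynomial in the $e^{\tau\cdot d}$. Divisors generate $R$. By induction on degree, $(y(A\log t),\phi)$ satisfies (7.5) for every $\phi\in R$.

The Poincaré pairing is nondegenerate on $R$. Indeed, the universal complete intersection in $X\times\prod_j|L_j|$ is a fibre product of projective bundles over $X$, so its cohomology restricts onto $R$. By Deligne's invariant cycle and semisimplicity theorems [De, 4.1.1 and 4.2.6], $R$ is the space of invariants of a semisimple monodromy representation that preserves the pairing.

So $s_Y(0;t)=t^\mu y(A\log t)$ satisfies (7.5). This is the first assertion of Theorem D. It gives Gamma I at $0$ whenever $T_{\rm con}(Y)$ is a simple rightmost eigenvalue. Conversely, if Gamma I holds at $0$, then $T_Y(0)=T_{\rm con}(Y)$ by Lemma 1(c) and (3.1). ∎
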